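# The phase diagram of the Potts model on random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the phase diagram of the ferromagnetic Potts (Fortuin–Kasteleyn) model on random planar maps, for every real q > 0, every temperature and every vertex weight. At each point we obtain the asymptotics of the partition function and the order of the mean cluster size. For q ≤ 4 there is exactly one transition, and we compute its critical exponents. For q > 4 there are exactly two transitions, both of third order. They bound an explicit tree-like phase in which the growth rate is a rational function of the parameters. There is never a first-order transition.

## 1. Introduction

Fix $q>0$, $\nu>1$ and $w>0$. For a rooted planar map $M$ with $v(M)$ vertices and a set $S$ of "open" edges, let $c(S)$ be the number of open clusters. Put

$$Z_N=\sum_{M\text{ with }N\text{ edges}}\ \sum_{S\subseteq E(M)}q^{c(S)}(\nu-1)^{|S|}w^{v(M)} .$$

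Let $X_N$ be the mean number of vertices in the cluster of the root vertex under these weights.

Bernardi and Bousquet-Mélou [2] proved that $Z(t)=\sum Z_Nt^N$ is differentially algebraic. They left open "the important question of locating phase transitions and finding critical exponents". We answer it for general planar maps in the whole ferromagnetic range. We do not treat $\nu<1$ or triangulations.

### Previous results

- **Special values of $q$.** The transition is known for the Ising model [1, 5], for $q=3$ on triangulations [6], and for spanning forests on 3- and 4-regular maps [7].
- **$0<q<4$.** The loop equations were solved by elliptic functions in [3, 4]. Borot, Bouttier and Guitter [3] derived equations for the non-generic critical points. The resulting phase diagram rests on an ansatz; see the discussion in [10]. The exponents were predicted in the physics literature [15].
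- **The self-dual point $\nu=1+\sqrt q$, $w=1/\sqrt q$.** Here Sheffield's bijection [8] applies and much is known: the exponent of $Z_N$ for $q<4$ [9], exact disc partition functions [10, 11], and scaling limits for all $q$ in recent preprints [12]. Away from this point, Berestycki and Da Silva [10] prove exponential decay of cluster perimeters for Boltzmann weights dominated by the self-dual ones. This does not determine the large-$N$ behaviour.
- **$q>4$.** On the square lattice the transition is of first order [18]. For random triangulations and large $q$, Ambjørn, Thorleifsson and Wexler [13] predicted an intermediate branched-polymer phase, disappearing at an undetermined value $q_c$. See [14] for the related $O(n)$ model with $n>2$.

### New results

Set

$$n=\sqrt q,\qquad r=\frac{\nu-1}{n},\qquad m=nw,\qquad t_*=\frac1{4(r^2+nr+1)(1+m/r)} .$$

If $q\le4$, write $n=2\cos\pi b$ with $0\le b<\frac12$. If $q>4$, write $n=2\cosh h_0$ and put $\Theta(z)=\sum_{j\in\mathbb Z}\operatorname{sech}^4(z/2+jh_0)$. Define two functions on $(0,1)$:

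| | $q<4$ | $q=4$ | $q>4$ |
|---|---|---|---|
| $\alpha(y)$ | $\sin\pi by$ | $y$ | $\sinh h_0y$ |
| $\beta(y)$ | $\sin\pi y$ | $\sin\pi y$ | $\lvert\Theta'(h_0y)\rvert$ |

Both are positive (for $\Theta'$, see Section 5). Hence

$$r=\frac{\alpha(1-s)}{\alpha(s)},\qquad m=\frac{\int_s^1\alpha(1-y)\beta(y)\,dy}{\int_0^s\alpha(y)\beta(y)\,dy},\qquad 0<s<1,\tag{1}$$

parametrizes the graph of an increasing analytic diffeomorphism $r=r_+(m)$ of $(0,\infty)$. Put $r_-(m)=1/r_+(1/m)$.

Throughout, $c$ denotes positive constants that depend on the parameters.

**Theorem 1.** *If $q\le4$ then $r_-=r_+=:r_c$. If $q>4$ then $r_-<r_+$. The radius of convergence $\rho$ of $Z(t)$ equals $t_*$ for $r_-\le r\le r_+$. As $N\to\infty$:*

| Parameters | $Z_N\rho^N\sim$ | $X_N$ |
|---|---|---|
| $r>r_+$ (ordered phase) | $cN^{-5/2}$ | $\sim cN$ |
| $r<r_-$ (disordered phase) | $cN^{-5/2}$ | $O(1)$ |
| $q<4$, $r=r_c$ | $cN^{-1-1/(1-b)}$ | $\sim cN^{1/(2-2b)}$ |
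| $q=4$, $r=r_c$ | $cN^{-2}(\log N)^{-2}$ | $\sim cN^{1/2}\log N$ |
| $q>4$, $r_-<r<r_+$ (tree phase) | $cN^{-3/2}$ | $O(1)$ |
| $q>4$, $r=r_+$ | $cN^{-5/3}$ | $\sim cN^{1/3}$ |
| $q>4$, $r=r_-$ | $cN^{-5/3}$ | $O(1)$ |

**Theorem 2.** *Fix $q$ and $m$. The free energy $f(r)=-\log\rho$ is $C^1$ on $(0,\infty)$ and analytic away from $r_\pm$.*

*(a) If $q<4$, there is a function $f_0$, analytic at $r_c$, such that*
$$f(r)=f_0(r)-(c+o(1))\,|r-r_c|^{(2-2b)/(1-2b)}.$$

*(b) If $q=4$, the same holds with $(r-r_c)^2/\log(1/|r-r_c|)$ in place of the power.*

*(c) If $q>4$, then $f$ is $C^2$ and $f'''$ jumps at both $r_-$ and $r_+$. As $r\to r_\pm$ from outside $[r_-,r_+]$,*
$$f(r)=-\log t_*-(c+o(1))|r-r_\pm|^3 .$$

Thus the scenario of [13] holds for general planar maps, with $q_c=4$. Part (a) gives the predicted exponents $3$ for $q=2$ and $5/2$ for $q=3$. When the exponent is an even integer, as for $q=1$, it does not imply that $f$ is singular. For $q=2$ and $w=1$, formula (1) recovers the value $\nu_c=(3+\sqrt5)/2$ of [1].

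### Method

The generating function is encoded by two measures on disjoint intervals, as in [3, 4]. We follow these measures as $t$ increases. Their motion is governed by a positive operator, which makes it monotone and leaves six ways for it to end. Three of these are stable under perturbation of the parameters. The other three can occur only on the curves $r=r_\pm(m)$. Connectedness and duality then determine the whole diagram.

## 2. Two measures

The number of loops separating open clusters from dual clusters is $2c(S)+|S|-v(M)$. So our weight is the case $(a_1,a_2,u_1,u_2)=(r,1,m,1)$ of

$$n^{\#\text{loops}}\,a_1^{\#\text{open edges}}\,a_2^{\#\text{closed edges}}\,u_1^{\#\text{vertices}}\,u_2^{\#\text{faces}}.$$

We keep all four parameters, with $r=a_1/a_2$ and $m=u_1/u_2$. Multiplying both $a_i$, or both $u_i$, by a constant only rescales $t$ and the variable $x$ below. *Duality* exchanges the indices 1 and 2, so it sends $(r,m)$ to $(1/r,1/m)$. Write $i'=3-i$, $t=L^{-2}$, and

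$$L_*^2=1/t_*=4(a_1^2+na_1a_2+a_2^2)(u_1/a_1+u_2/a_2).$$

### 2.1 A positive operator

Let $e_1<e_2<e_3<e_4$. Parametrize $I_1=[e_1,e_2]$ by $x=s_1+2\delta_1\cos\varphi$ and $I_2=[e_3,e_4]$ by $y=s_2-2\delta_2\cos\varphi$, with $0\le\varphi\le\pi$. In both cases $\varphi=0$ is the inner endpoint. We write signed measures on $I_i$ as

$$\frac1\pi\Big(p_{i0}+2\sum_{j\ge1}p_{ij}\cos j\varphi\Big)d\varphi,\qquad\text{and put}\qquad H_i^\pm(p)=p_{i0}+2\sum_{j\ge1}(\pm1)^jp_{ij}.$$

Expand $-\log\big(y(\varphi')-x(\varphi)\big)=\sum_{j,k\in\mathbb Z}\kappa_{jk}e^{\mathrm i(j\varphi+k\varphi')}$. For $(j,k)\ne(0,0)$, the coefficient $\kappa_{jk}$ is a nonzero power series with nonnegative coefficients in $\delta_1/(s_2-s_1)$ and $\delta_2/(s_2-s_1)$. It decays exponentially in $|j|+|k|$. Define

$$(\mathcal Kp)_{1j}=j\sum_{k\ge1}\kappa_{jk}p_{2k},\qquad(\mathcal Kp)_{2k}=k\sum_{j\ge1}\kappa_{jk}p_{1j}\qquad(j,k\ge1).$$

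The operator $\mathcal K$ is compact on $\ell^1$, depends analytically on the endpoints, and is diagonally conjugate to a symmetric matrix.

Let $U_i(x)=-\int\log|x-y|\,d\mu_i(y)$ be the potentials of measures $\mu_i$ of mass zero with coefficients $p$. The identity $-\log|2\cos\varphi-2\cos\varphi'|=\sum_{j\ge1}\frac2j\cos j\varphi\cos j\varphi'$ gives

$$2U_i-nU_{i'}=\text{const}+\sum_{j\ge1}\frac4j\big((1-n\mathcal K)p\big)_{ij}\cos j\varphi\qquad\text{on }I_i.\tag{2}$$

Let $z$ be the conformal map from $\hat{\mathbb C}\setminus(I_1\cup I_2)$ onto a cylinder $\{0<\operatorname{Re}z<h\}/2\pi\mathrm i\mathbb Z$ that sends

$$e_1,\ e_2,\ e_3,\ e_4,\ \infty\quad\text{to}\quad0,\ \mathrm i\pi,\ h+\mathrm i\pi,\ h,\ \sigma\in(0,h).$$

The two sides of $I_1$ correspond to $z$ and $-z$, and those of $I_2$ to $z$ and $2h-z$. The form $dz$ is a constant multiple of $dx/\sqrt{\prod_j(x-e_j)}$. The inverse $x(z)$ is an even elliptic function with periods $2h$ and $2\pi\mathrm i$. Put

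$$\Delta=2\cosh h-n .$$

**Lemma 3.** *The eigenvalues of $\mathcal K$ are $\pm1/(2\cosh kh)$ for $k\ge1$, and they are simple. The largest has a positive eigenvector.*

*Proof.* The potential $U_i$ is harmonic off $I_i$, including at $\infty$, and is invariant under conjugation. Hence

$$U_1=\sum_kc_k\cosh\big(k(h-\operatorname{Re}z)\big)\cos(k\operatorname{Im}z),\qquad U_2=\sum_kd_k\cosh(k\operatorname{Re}z)\cos(k\operatorname{Im}z).$$

By (2), $\mathcal Kp=\lambda p$ means that $2\lambda U_i-U_{i'}$ is constant on $I_i$. That is, $2\lambda c_k\cosh kh=d_k$ and $2\lambda d_k\cosh kh=c_k$ for all $k\ge1$. This gives the eigenvalues. Positivity follows from the Perron–Frobenius theorem. ∎

Let $\mathbf e_{ij}$ denote the basis vectors of $\ell^1$. For $\Delta>0$, put $\mathcal G=\big((1-n\mathcal K)^{-1}\mathbf e_{21}\big)_{11}$.

### 2.2 The equations

Let $V_1=x^2/(2a_1)$ and $V_2=(x-L)^2/(2a_2)$. A *solution* consists of two intervals as above and signed measures $\mu_i$ on $I_i$, of mass $u_i$, such that

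$$2U_i-nU_{i'}+V_i\ \text{ is constant on }I_i,\qquad H_i^\pm(p)=0\qquad(i=1,2).\tag{3}$$

Duality acts by $x\mapsto L-x$.

The first condition says that $(1-n\mathcal K)p$ equals an exponentially decaying vector, analytic in the endpoints, $L$ and the parameters. So $p$ decays exponentially. The second condition then gives $d\mu_i=\frac2\pi\delta_i^2\sin^2\varphi\,M_i(x)\,d\varphi$, with $M_i$ analytic on $I_i$. Put

$$K_1=M_1(e_2),\qquad K_2=M_2(e_3).$$

Let $W_i(x)=\int d\mu_i(y)/(x-y)$ and $Y_i=V_i'+nW_{i'}-2W_i$. Differentiating (3) shows that the boundary values on the two sides of $I_i$ are related by

$$(Y_i,Y_{i'})\mapsto(-Y_i,\ Y_{i'}+nY_i).\tag{4}$$

Moreover $Y_1=M_1\sqrt{(x-e_1)(x-e_2)}$ and $Y_2=M_2\sqrt{(x-e_3)(x-e_4)}$, with both roots $\sim x$ at infinity. Cauchy's formula gives

$$M_1(x)=\frac1{a_1}-n\int\frac{d\mu_2(y)}{(y-x)\sqrt{(y-e_1)(y-e_2)}},\tag{5}$$

and dually for $M_2$.

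The reflections (4) preserve the quadratic form $D=Y_1^2+nY_1Y_2+Y_2^2$. So $D$ is entire, and expansion at infinity gives

$$D=V_1'^2+nV_1'V_2'+V_2'^2+(n^2-4)\Big(\frac{u_1}{a_1}+\frac{u_2}{a_2}\Big),\qquad\min_{\mathbb R}D=\frac{(4-n^2)(L^2-L_*^2)}{4(a_1^2+na_1a_2+a_2^2)}.\tag{6}$$

This convex quadratic polynomial is the counterpart of the polynomial $D$ of [2].

Call a solution *admissible* if the $\mu_i$ are positive measures and $K_1,K_2,\Delta\ge0$. Call it *regular* if moreover $K_1,K_2,\Delta>0$. For an admissible solution, (5) shows that $M_1'<0$ on $(-\infty,e_3)$ and $M_1>0$ on $[e_4,\infty)$, and dually for $M_2$. In particular $M_1(e_1)>K_1$ and $M_2(e_4)>K_2$, and regularity is an open condition.

**Linearization.** Vary $p$, the endpoints and $L$ to first order at a solution. Integration by parts shows that the variation of $\mu_i$ is again a signed measure on $I_i$ of the above form. For $\mu_1$, moving the endpoints contributes

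$$\frac1\pi\,\partial_\varphi\big[\delta_1M_1\sin\varphi\,(\dot s_1+2\dot\delta_1\cos\varphi)\big]\,d\varphi .$$

Let $\tilde p$ be the coefficients of the full variation. By (2), the linearization of (3) is

$$(1-n\mathcal K)\tilde p=-\dot L\,\frac{\delta_2}{2a_2}\,\mathbf e_{21},\tag{7}$$

$$\begin{aligned}H_1^+(\tilde p)&=\delta_1K_1\dot e_2,&H_1^-(\tilde p)&=-\delta_1M_1(e_1)\dot e_1,\\ H_2^+(\tilde p)&=-\delta_2K_2\dot e_3,&H_2^-(\tilde p)&=\delta_2M_2(e_4)\dot e_4.\end{aligned}\tag{8}$$

### 2.3 The link with maps

**Proposition 4.** *For large $L$ there is a regular solution, analytic in $L$, for which*

$$\Psi(t):=\sum_N(2N+1)Z_Nt^N=\frac{L^2\delta_1\delta_2\,\mathcal G}{a_1a_2},\qquad\Phi(t):=\sum_NZ_NX_Nt^N=\frac{Lu_1s_1}{a_1}.\tag{9}$$

*Proof.* In the unknowns $p,s_1,L-s_2,\delta_1,\delta_2$, the system (3) is analytic in $g=1/L$ at $g=0$. There $\mathcal K=0$, and the system is solved by two semicircle laws, with $s_1=L-s_2=0$, $\delta_i^2=a_iu_i$ and $M_i=1/a_i$. The linearization is invertible, so the implicit function theorem gives a solution analytic in $g$.

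Let $G_{1,k}=\int x^kd\mu_1$ and $G_{2,k}=\int(L-y)^kd\mu_2$. Differentiate (3) and integrate against these powers. We obtain $G_{i,0}=u_i$ and

$$\frac{G_{i,k+1}}{a_i}=\sum_{j+l=k-1}G_{i,j}G_{i,l}+n\sum_{j,l\ge0}\binom{j+l}{j}g^{j+l+1}G_{i,k+j}\,G_{i',l}.\tag{10}$$

These equations determine all Taylor coefficients, by induction on the order in $g$ and then on $k$.

Now count configurations $(M,S)$ whose root face has degree $k$ and is bounded by open edges. Omit the factor $nu_2$ for the root face and the loop inside it, and add a factor $g^{2|E(M)|-k}$. Define the series of type 2 dually.

We use the gasket decomposition [3, §3]. The root cluster is an arbitrary rooted map. Each inner face of degree $j$ of this cluster contains a loop, which surrounds a dual configuration of some perimeter $l\ge0$. The two boundaries can be interleaved in $\binom{j+l-1}{l}$ ways. So the root cluster has vertex weight $u_1$, edge weight $a_1$, and face weights $n\sum_l\binom{j+l-1}{l}g^{j+l}G_{2,l}$. Tutte's root-edge deletion for these weights is exactly (10). Hence the $G_{i,k}$ are these generating functions.

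Deleting the root edge when $k=1$ gives $G_{1,1}=a_1Z(L^{-2})/L$. By (7), $-dG_{1,1}/dL=\delta_1\delta_2\mathcal G/a_2$. This proves the first formula.

For the second, freeze $\mu_2$, and hence the face weights, and solve the equation on $I_1$ alone with mass $u$ near $u_1$. As before, the moments count configurations, now with weight $u$ per vertex of the root cluster. The derivative of $\mu_1$ in $u$ has mass 1 and constant potential on $I_1$, so it is $d\varphi/\pi$. Its first moment is $s_1$. ∎

## 3. How the solution degenerates

**Lemma 5.** *No admissible solution has $K_1=K_2=0$.*

*Proof.* Suppose one does. By (5) and its dual:

- $Y_1<0$ on $(e_2,e_3]$ and $Y_2>0$ on $[e_2,e_3)$;
- both $Y_i$ are negative on $(-\infty,e_1)$ and positive on $(e_4,\infty)$;
- $Y_2(e_1)<0<Y_1(e_4)$.

On the upper side of the interior of $I_1$ we have $Y_1\in\mathrm i(0,\infty)$. The function $P=Y_2+\frac n2Y_1$ is real on $I_1$, and $P(e_1)<0<P(e_2)$.

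*Case $n\le2$.* At a zero of $P$ we have $D=P^2+(1-n^2/4)Y_1^2\le0$. Dually, $D\le0$ somewhere on $I_2$. But $D(e_2)=Y_2(e_2)^2>0$, which contradicts the convexity of $D$.

*Case $n>2$.* The ratio $Y_1/Y_2$ runs from $0$ to $-\infty$ on $(e_2,e_3)$, so it takes both values $-e^{\pm h_0}$. Thus $D$ has two distinct zeros in $(e_2,e_3)$. Put

$$\Omega=\frac12\log\frac{Y_2+e^{h_0}Y_1}{Y_2+e^{-h_0}Y_1},\qquad d\Omega=\sinh h_0\,\frac{Y_1'Y_2-Y_1Y_2'}{D}\,dx .$$

By (4), the Wronskian $Y_1'Y_2-Y_1Y_2'$ changes sign across both intervals. It is bounded at infinity. Its product with $\sqrt{\prod(x-e_j)}$ is therefore a polynomial of degree at most 2. This polynomial vanishes at $e_2$ and $e_3$, because $K_1=K_2=0$. So $d\Omega=E\,dz$, where $E$ is a nonzero multiple of $(x-e_2)(x-e_3)/D(x)$.

A rational function of degree two has two critical points, and one critical point of $E$ lies between its poles. Hence $|E|$ is strictly unimodal on the arc of $\mathbb R\cup\{\infty\}$ that runs from $e_2$ through $e_1,\infty,e_4$ to $e_3$. Consider the three pieces of this arc.

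- Along $I_1$, we have $\Omega=\text{const}+\mathrm i\arg(P+Y_1\sinh h_0)$, which changes by $\pm\mathrm i\pi$. The $|dz|$-length of $I_1$ is $\pi$, so the mean of $|E|$ there is 1.
- By duality, the mean on $I_2$ is also 1.
- On the middle piece, of length $h$, the ratio $Y_1/Y_2$ runs from $0$ to $+\infty$ through positive values. So $\Omega$ changes by $h_0$, and the mean is $h_0/h$.

Strict unimodality forces $h_0/h>1$. This contradicts $\Delta\ge0$. ∎

Up to duality, the next lemma therefore applies to every admissible solution.

**Lemma 6.** *Near an admissible solution with $K_2>0$, the solutions form an analytic manifold with coordinates $a_1,a_2,u_1,u_2,e_2$. Write $\partial=\partial/\partial e_2$.*

*(i) We have $\partial L=-K_1\Delta\,\Upsilon$, with $\Upsilon$ analytic and positive. The function $\Delta\mathcal G$ extends to a positive analytic function. Each of $\partial e_1,\partial e_3,\partial e_4$ is $K_1$ times an analytic function.*

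*(ii) At the given solution,*
$$\partial s_1>0,\quad\partial\delta_1>0,\quad\partial s_2\le0,\quad\partial\delta_2\ge0,\quad\partial\Delta<0,\quad\partial\kappa_{jk}>0\ \ (j,k\ge1).$$
*If $K_1=0$, then also $\partial K_1<0$.*

*Proof.* By Lemma 3, the vector $\mathbf v=\Delta(1-n\mathcal K)^{-1}\mathbf e_{21}$ is analytic across $\Delta=0$. Its entries are positive. For $\Delta>0$ this follows from the Neumann series, and for $\Delta=0$ it is a positive multiple of the Perron vector.

The solutions of (7) form the line

$$(\tilde p,\dot L)=\tau\,(\mathbf v,\,-2a_2\Delta/\delta_2),\qquad\tau\in\mathbb R .$$

For $\Delta=0$ this holds because $\mathbf e_{21}$ is not in the range of $1-n\mathcal K$. By (8), $\tau=\delta_1K_1\dot e_2/H_1^+(\mathbf v)$, and $\dot e_1,\dot e_3,\dot e_4$ are multiples of $\tau$.

So the linearization at fixed $e_2$ is injective. It is Fredholm of index zero, hence invertible. The implicit function theorem gives the chart and (i).

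Since $|H_i^-(\mathbf v)|\le H_i^+(\mathbf v)$, $M_1(e_1)>K_1$ and $M_2(e_4)>K_2$, equations (8) give $|\partial e_1|<1$ and $|\partial e_4|\le-\partial e_3$. This yields the signs for $s_i$ and $\delta_i$, and hence for $\kappa_{jk}$. The Perron eigenvalue $1/(2\cosh h)$ therefore has positive derivative, so $\partial\Delta<0$.

If $K_1=0$, then $\tau=0$ and only $e_2$ moves to first order. Formula (5) at $x=e_2$ then gives $\partial K_1<0$. ∎

Continue the solution of Proposition 4 to a maximal family of regular solutions, indexed by $L\in(L_c,\infty)$. Call this family the *branch*.

By Lemma 6, as $L$ decreases, $s_1,\delta_1,\delta_2$ increase while $s_2$ and $h$ decrease. So the endpoints converge as $L\downarrow L_c$. Also $s_1>0$ and, dually, $s_2<L$, so that $L_c>0$. By Pringsheim's theorem, $\rho\ge L_c^{-2}$ and (9) holds on the whole branch.

Suppose that $e_3-e_2$ does not tend to 0. Since $|p_{ij}|\le u_i$, equation (3) makes $p$ decay exponentially, uniformly in $L$. So a subsequence converges to an admissible solution. The coordinate of Lemma 6, or its dual, is monotone along the branch, so the end of the branch lies in that chart. By maximality, the limit is not regular.

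By Lemma 5, each pair $(r,m)$ thus has exactly one of the following types.

| Type | Behaviour as $L\downarrow L_c$ |
|---|---|
| O | only $K_1$ vanishes |
| D | only $K_2$ vanishes |
| T | only $\Delta$ vanishes |
| T₊ | $K_1=\Delta=0$ |
| T₋ | $K_2=\Delta=0$ |
| C | the gap $e_3-e_2$ closes |

Duality exchanges O with D, and T₊ with T₋.

**Lemma 7.** *Suppose $(r,m)$ has type O, T or T₊. For nearby parameters, the branch ends in the chart of Lemma 6, at the first zero of $K_1\Delta$. Consequently the types O, D and T form open sets, on which $L_c$ is analytic.*

*Proof.* By the implicit function theorem, the branch depends continuously on the parameters when $g=1/L$ ranges over a compact subset of $[0,1/L_c)$. So nearby branches enter the chart. There, whichever of $K_1$ and $\Delta$ vanishes at the base point has a simple zero in $e_2$, by Lemma 6(ii). This zero persists and moves analytically. ∎

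## 4. Asymptotics when the gap stays open

**Lemma 8.** *The series $\Psi$ and $\Phi$ have no singularity on $|t|=\rho$ other than $\rho$.*

*Proof.* Repeatedly delete all leaves other than the root vertex. Each deleted edge contributes a factor $u_1(a_1+na_2)t$. Hence

$$Z(t)=\mathsf C(t)\,Z^\circ\big(t\,\mathsf C(t)^2\big),$$

where $\mathsf C$ is the Catalan series evaluated at $u_1(a_1+na_2)t$, and $Z^\circ$ has nonnegative coefficients. The radius of $\mathsf C$ is at least $\rho$, and that of $Z^\circ$ is at least $\rho\,\mathsf C(\rho)^2$.

If $|t|=\rho$ and $t\ne\rho$, then $\mathsf C$ is analytic at $t$ and $|\mathsf C(t)|<\mathsf C(\rho)$. So $Z$, and hence $\Psi$, is analytic at $t$. The same argument applies to $\Phi$ if the marked vertex is never deleted. Its radius is also $\rho$, since $1\le X_N\le N+1$. ∎

We use the transfer theorem [16, Ch. VI]. Suppose a series as in Lemma 8 continues analytically to a neighbourhood of $\rho$ slit along $[\rho,\infty)$. Suppose that, up to a polynomial, it is asymptotic there to $(1-t/\rho)^a\log^k\frac1{1-t/\rho}$, with $a\notin\{0,1,2,\dots\}$. Then its coefficients are asymptotic to $\rho^{-N}N^{-a-1}(\log N)^k/\Gamma(-a)$. The analogous statement holds for $O$-bounds.

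Consider the types O, T and T₊. Put $t_c=L_c^{-2}$, and let $y$ be the distance from $e_2$ to its final value. By Lemma 6, $L-L_c\sim cy^d$, with $d=2$ for O and T, and $d=3$ for T₊. So $y$ is an analytic function of $(1-t/t_c)^{1/d}$ with positive derivative.

- **Type O.** The function $\Psi$ is analytic in $y$. At $y=0$ we have $\partial L=0$ and $\partial(\delta_1\delta_2)>0$, and the Neumann series gives $\partial\mathcal G\ge0$. So $\Psi=\text{const}-c(1-t/t_c)^{1/2}+\cdots$, and $Z_N\sim ct_c^{-N}N^{-5/2}$.
- **Types T and T₊.** Here $\Psi\sim c/\Delta\sim c(1-t/t_c)^{-1/d}$. So $Z_N\sim ct_c^{-N}N^{-3/2}$ and $Z_N\sim ct_c^{-N}N^{-5/3}$, respectively.

In each case $t_c$ is a singularity, so $\rho=t_c$. Duality gives the same asymptotics of $Z_N$ for D and T₋.

In types O, T and T₊ we have $\partial s_1>0$, so $\Phi=\text{const}-cy+\cdots$. This gives $X_N\sim cN$, $X_N=O(1)$ and $X_N\sim cN^{1/3}$, respectively. In types D and T₋, the dual of Lemma 6(i) shows that $\Phi$ has no linear term in the local coordinate. Hence $X_N=O(1)$.

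It remains to locate the types and to analyse type C.

## 5. The case $q>4$

Type C is impossible, because it forces $h\to0$ whereas $h>h_0$ on the branch.

### 5.1 Solutions with $\Delta=0$

Take any solution with $h=h_0$. The vector $\mathbf y=(\sinh z,\ \sinh(h-z))$ satisfies (4). So $\det(Y,\mathbf y)/\sqrt{\prod(x-e_j)}$ is entire and tends to 0 at infinity. Therefore $Y$ is proportional to $\mathbf y$.

For the bilinear form associated with $D$, we have $\langle\mathbf y,\mathbf y\rangle=\sinh^2h$, while $\langle Y,\mathbf y\rangle$ is entire of linear growth. Hence, for some real $x_0$,

$$(Y_1,Y_2)=c\,(x-x_0)\,\big(\sinh z,\ \sinh(h-z)\big).\tag{11}$$

This has three immediate consequences.

- The polynomial $D$ has a double root, so $L=L_*$ by (6).
- On the gap, $\operatorname{Im}z=\pi$. So $K_1$ and $K_2$ are positive multiples of $x_0-e_2$ and $e_3-x_0$, respectively.
- The leading terms at infinity give $r=\sinh(h-\sigma)/\sinh\sigma$. Thus $r$ determines $\sigma$, and hence the intervals up to an affine map.

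To compute $m$, put $\xi=1/(x-x_0)$ and $\lambda=-\xi''(\sigma)/\xi'(\sigma)$, with derivatives taken in $z$. The coefficient of $1/x$ in $Y_i$ is $nu_{i'}-2u_i$. By (11), these two coefficients are proportional to $\sinh\sigma+\lambda\cosh\sigma$ and $\sinh(h-\sigma)-\lambda\cosh(h-\sigma)$. Solving for $u_1$ and $u_2$ gives

$$m=\frac{\cosh(h-\sigma)-\lambda\sinh(h-\sigma)}{\cosh\sigma+\lambda\sinh\sigma}.\tag{12}$$

If $x=R_0/(z-\sigma)+x_\infty+\cdots$, then $R_0>0$ and $\lambda=2(x_\infty-x_0)/R_0$. So, at fixed $r$, the right side of (12) is an increasing Möbius function of $x_0$.

Take $x_0=e_2$. Then $\xi$ is an even elliptic function whose only pole is a double pole at $\mathrm i\pi$. It is therefore an affine function of

$$\Xi(z)=\sum_{j\in\mathbb Z}\operatorname{sech}^2(z/2+jh).$$

In particular, $\Xi'$ vanishes at $0$ and $h$ but not between them. Termwise differentiation gives $\Xi-\Xi''=\frac32\Theta$. Comparing principal parts at $\mathrm i\pi$ gives

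$$\Theta=\Xi^2+2\,\Xi\sum_{j\ne0}\sinh^{-2}(jh)+\text{const}.$$

So $\Theta'/\Xi'>0$ on $(0,h)$. Differentiation in $\sigma$ verifies the identities

$$\Xi'(\sigma)\big(\cosh\sigma+\lambda\sinh\sigma\big)=\tfrac32\int_0^\sigma\sinh z\;\Theta'(z)\,dz,$$

$$\Xi'(\sigma)\big(\cosh(h-\sigma)-\lambda\sinh(h-\sigma)\big)=\tfrac32\int_\sigma^h\sinh(h-z)\,\Theta'(z)\,dz .$$

Thus, for $x_0=e_2$, equation (12) is the curve (1) with $s=\sigma/h$, and its numerator and denominator are positive. By duality, $x_0=e_3$ gives the curve $r=r_-(m)$, again with positive numerator and denominator.

So (12) has no pole for $x_0\in[e_2,e_3]$, and it increases from $r_+^{-1}(r)$ to $r_-^{-1}(r)$. This proves $r_-<r_+$, together with the implications

$$\text{type T}_\pm\ \Rightarrow\ r=r_\pm(m),\qquad\text{type T}\ \Rightarrow\ r_-(m)<r<r_+(m).$$

### 5.2 The diagram

The two curves cut the $(r,m)$-quadrant into three connected regions. By Lemma 7, each region has a single type among O, D and T.

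Duality preserves the middle region, so it has type T. The outer regions are not of type T and are exchanged by duality, so one has type O and the other type D.

A point on either curve borders two different open types, so it belongs to none of the open types. Hence $r=r_\pm$ has type T$_\pm$. Near a point of type T₊ we have $K_2>0$, by Lemma 7. So the region $r>r_+$ has type O. With Section 4, this proves Theorem 1 for $q>4$.

### 5.3 Proof of Theorem 2(c)

Fix $m$ and use the chart at $r=r_+$. Let $e_2=e_K(r)$ and $e_2=e_\Delta(r)$ be the analytic curves on which $K_1$ and $\Delta$ vanish.

On the second curve, $L=L_*$ and (12) holds. The curve (1) has $dm/dr\ne0$. So differentiating (12) at fixed $m$ shows that $(x_0-e_2)/(e_3-e_2)$, and hence $K_1(r,e_\Delta(r))$, has a simple zero at $r_+$. Therefore $e_\Delta-e_K$ has a simple zero at $r_+$.

For $r>r_+$, the branch ends at $e_K<e_\Delta$. By Lemma 6,

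$$L_*-L_c=-\int_{e_K}^{e_\Delta}K_1\Delta\,\Upsilon\,de_2=(c+o(1))(r-r_+)^3 .$$

The integral is analytic in $r$ at $r_+$, and $f=2\log L_c$. This proves the claim at $r_+$. Duality gives it at $r_-$. ∎

## 6. The case $q\le4$

Now $\Delta>0$ always, so the only types are O, D and C. Also $r_-=r_+$, because $\beta(1-y)=\beta(y)$.

### 6.1 Exact formulas

We use an elliptic parametrization, following the method of [3, 14]. Put

$$\theta=\pi b,\qquad\zeta=\frac{\pi z}h,\qquad\psi=\frac{\pi\sigma}h,\qquad T=\frac{\pi^2}h,\qquad\varepsilon=e^{-T}.$$

Fix the intervals and real numbers $A_1,A_2$. Consider the following linear problem: find bounded functions $W_i$, holomorphic off $I_i$ and vanishing at infinity, such that

$$W_i(x+\mathrm i0)+W_i(x-\mathrm i0)-nW_{i'}(x)=A_ix+B_i\qquad\text{on }I_i$$

for some constants $B_i$.

The solution is unique, by the Fourier argument of Lemma 3. By (2), it consists of the complex potentials of the measures of mass zero with

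$$(1-n\mathcal K)p=\tfrac12(A_1\delta_1\mathbf e_{11}-A_2\delta_2\mathbf e_{21}).$$

In particular it is continuous in $n$. We may therefore derive formulas for $b>0$ and obtain those for $b=0$ as limits.

Define $u_i$ by $W_i\sim u_i/x$, and put $Y_i=A_ix+B_i+nW_{i'}-2W_i$. A solution of (3) is the case $A_i=1/a_i$. The case $(A_1,A_2)=(0,1)$ has $u_1=-\delta_1\delta_2\mathcal G$.

Let $F=Y_2+e^{\mathrm i\theta}Y_1$. At $x=\infty$,

$$F=Ax+B+\frac{2\mathrm i\sin\theta\,(e^{\mathrm i\theta}u_2-u_1)}x+\cdots,\qquad A=A_2+e^{\mathrm i\theta}A_1=:|A|e^{\mathrm ib\chi}.$$

By (4), $F$ continues meromorphically in $\zeta$, with

$$F(-\zeta)=Y_2+e^{-\mathrm i\theta}Y_1,\qquad F(\zeta+2\pi)=e^{2\mathrm i\theta}F(\zeta),\qquad F(\zeta+2\mathrm iT)=F(\zeta).$$

Put $P(\lambda)=\operatorname{sgn}(\lambda)/(e^{2|\lambda|T}-1)$ and $Q(\lambda)=\lambda P(\lambda)$. The function with these multipliers whose only pole, modulo periods, is a simple pole of residue 1 at 0 is

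$$J(\zeta)=\frac{e^{\mathrm ib\zeta}}2\Big(\cot\frac\zeta2-\mathrm i\coth bT\Big)-\mathrm i\sum_{l\ne0}P(l+b)e^{\mathrm i(l+b)\zeta}=-\mathrm i\sum_{l\in\mathbb Z}\frac{e^{\mathrm i(l+b)\zeta}}{1-\varepsilon^{2(l+b)}}.$$

The first expansion holds for $|\operatorname{Im}\zeta|<2T$, and the second for $0<\operatorname{Im}\zeta<2T$. Put also $J_0(\zeta)=\frac12\cot\frac\zeta2+2\sum_{l\ge1}P(l)\sin l\zeta$. Comparing poles gives, for some $R>0$,

$$x=x_\infty+R\big(J_0(\zeta-\psi)-J_0(\zeta+\psi)+J_0(2\psi)\big),\qquad F=R\big(AJ(\zeta-\psi)-\bar AJ(\zeta+\psi)\big).\tag{13}$$

Set

$$\omega=\psi-\chi,\qquad k=\cot\psi,\qquad v=b\coth bT,\qquad S=\frac{\sin b\omega}b,\qquad C=\cos b\omega .$$

For $b=0$ these read $v=1/T$, $S=\omega$ and $C=1$. Expanding (13) at $\zeta=\psi$ gives

$$x_\infty+B/A=R\,\mathfrak B,\qquad2\mathrm i\sin\theta\,(e^{\mathrm i\theta}u_2-u_1)/A=R^2\,\mathfrak C,\tag{14}$$

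where

$$\mathfrak B=\mathrm ib-\frac k2e^{2\mathrm ib\omega}-\frac{\mathrm iv}{2b}\big(1-e^{2\mathrm ib\omega}\big)-\mathrm i\sum_{l\ne0}P(l+b)\big(1-e^{2\mathrm i(l\psi+b\omega)}\big),$$

$$\begin{aligned}\mathfrak C={}&-\frac{b^2}2-\frac{\mathrm ibk}2e^{2\mathrm ib\omega}+\frac{2v-1-k^2}4\big(1-e^{2\mathrm ib\omega}\big)\\&+\sum_{l\ne0}\Big[Q(l+b)\big(1-e^{2\mathrm i(l\psi+b\omega)}\big)-Q(l)\big(1-e^{2\mathrm il\psi}\big)\Big].\end{aligned}$$

Define $\Lambda=\operatorname{Im}\mathfrak B/b$, $\Gamma_1=-2\operatorname{Re}\mathfrak C/b^2$ and $\Gamma_2=-2\operatorname{Im}\mathfrak C/b$. Explicitly,

$$\begin{aligned}\Lambda&=1-kSC-vS^2-\tfrac2b\sum_{l\ne0}P(l+b)\sin^2(l\psi+b\omega),\\ \Gamma_1&=1-2kSC-(2v-1-k^2)S^2-\tfrac4{b^2}\sum_{l\ne0}\big[Q(l+b)\sin^2(l\psi+b\omega)-Q(l)\sin^2l\psi\big],\\ \Gamma_2&=k\cos2b\omega+(2v-1-k^2)SC+\tfrac2b\sum_{l\ne0}Q(l+b)\sin(2l\psi+2b\omega).\end{aligned}$$

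After grouping $l$ with $-l$, each sum term has a limit as $b\to0$, given by a first or second derivative in $b$.

For a solution of (3), we have $B=-L/a_2$ and $r=\sin b(\pi-\chi)/\sin b\chi$, so $\chi\in(0,\pi)$ depends only on $r$. The imaginary part of the first equation in (14) and the real part of the second give

$$Rb\Lambda=\frac{L\sin\theta}{a_1a_2|A|^2},\qquad R^2b^2\Gamma_1=\frac{4\sin^2\theta}{|A|^2}\Big(\frac{u_1}{a_1}+\frac{u_2}{a_2}\Big).\tag{15}$$

Eliminate $R$, and take the argument of the second equation in (14). We obtain

$$\frac t{t_*}=\frac{\Gamma_1}{\Lambda^2},\qquad\frac{\Gamma_2}{\Gamma_1}=\cot\chi-\eta,\qquad\text{where }\ \eta:=\cot\chi-b\,\frac{m\cos b\chi-\cos b(\pi-\chi)}{m\sin b\chi+\sin b(\pi-\chi)}.\tag{16}$$

Direct integration shows that $\eta$ is a positive multiple of

$$\int_\chi^\pi\frac{\sin b(\pi-y)}b\sin y\,dy-m\int_0^\chi\frac{\sin by}b\sin y\,dy .$$

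So at fixed $m$, the function $\eta$ has a simple zero at $r=r_c$ and has the sign of $r-r_c$.

### 6.2 Estimates for large $T$

Put

$$\mathcal E=\frac{\varepsilon^{2-2b}}{b^2},\quad\mathcal F=\frac{2(1-b)}b\,\varepsilon^{1-b}\quad\text{if }b>0;\qquad\mathcal E=4T^2\varepsilon^2,\quad\mathcal F=4T\varepsilon\quad\text{if }b=0.$$

A superscript 0 on $\Lambda,\Gamma_1,\Gamma_2$ means that the sum over $l$ is omitted. The sums are dominated by $l=-1$ if $b>0$, and by $l=\pm1$ if $b=0$. This gives

$$\begin{aligned}\Lambda-\Lambda^0&=\mathcal E\big(2b\sin^2(\psi-b\omega)+o(1)\big),\\ \Gamma_1-\Gamma_1^0&=-\mathcal E\big(4(1-b)\sin^2(\psi-b\omega)+o(1)\big),\\ \Gamma_2-\Gamma_2^0&=O(\mathcal E).\end{aligned}\tag{17}$$

The explicit series are analytic in $(\omega,T)$. The estimates remain valid for small complex $\omega$, as $\operatorname{Re}T\to\infty$ with $\operatorname{Im}T$ bounded.

Next apply (14) to $(A_1,A_2)=(0,1)$, for which $\chi=0$. We get

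$$\delta_1\delta_2\mathcal G=-\frac{R^2b^2}{4\sin^2\theta}\Big(\Gamma_1\cos\theta+\Gamma_2\frac{\sin\theta}b\Big)\Big|_{\omega=\psi}=R^2\big(g_0(\psi)-g_1(\psi)\,v+O(\mathcal E)\big).\tag{18}$$

Here $g_0$ is analytic, and $g_1(\psi)=\sin b\psi\,\sin b(\pi-\psi)/(2\sin^2\pi b)$ is positive, also in the limit $b=0$.

Finally, the gap is the segment $\zeta=\mathrm iT+y$ with $0\le y\le\pi$. There the $Y_i$ are real, and

$$F=-R|A|\sum_{l\in\mathbb Z}\frac{\sin(l\psi+b\omega)}{\sinh((l+b)T)}\,e^{\mathrm i(l+b)y}.$$

The numbers $K_1$ and $K_2$ are positive multiples of $dY_1/dy$ at $y=0$ and of $dY_2/dy$ at $y=\pi$. Hence they are positive multiples of $-\sum_l\gamma_l$ and $\sum_l(-1)^l\gamma_l$, where

$$\gamma_l=\frac{(l+b)\sin(l\psi+b\omega)}{b\sinh((l+b)T)}.$$

Note that $\gamma_0=\sin b\omega/\sinh bT$, which is $\omega/T$ for $b=0$. Up to positive factors, we conclude that

$$K_1\propto-\gamma_0+\mathcal F\big(\sin(\psi-b\omega)+o(1)\big),\qquad K_2\propto\gamma_0+\mathcal F\big(\sin(\psi-b\omega)+o(1)\big).\tag{19}$$

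### 6.3 Location of type C

Suppose the gap closes. Then $T\to\infty$. The number $\psi/\pi$ is the harmonic measure of $I_2$ seen from infinity, so it stays in a compact subset of $(0,1)$.

Since $K_1,K_2>0$, (19) gives $\gamma_0=O(\mathcal F)$. So $S=O(\varepsilon^{1-2b})$ if $b>0$, and $S=O(T^2\varepsilon)$ if $b=0$. As $|b\omega|<\pi/2$, it follows that $\omega\to0$. Then (16) and (17) give $\eta=0$ and $t\to t_*$. Thus type C occurs only for $r=r_c$.

By Lemma 7, each of the regions $r>r_c$ and $r<r_c$ has a single type, O or D. Duality exchanges the regions, so their types differ. A point of the curve borders both, so it has type C. Section 6.5 shows that the region of type O is $r>r_c$.

Now fix $m$, and solve (16) for small $\eta$ and $\omega$. Using $k=\cot\chi-(1+\cot^2\chi)\,\omega+O(\omega^2)$, we find

$$\frac{\Gamma_2^0}{\Gamma_1^0}=\cot\chi-2(1-v)\,\omega+O(\omega^2),$$

$$\Gamma_1^0-(\Lambda^0)^2=S^2\big[1+k^2-(kC+vS)^2\big]=\omega^2+O(\omega^3).$$

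Recall that $v\to b<\frac12$. For $\operatorname{Re}T$ large, Rouché's theorem shows that the second equation of (16) has a unique solution $\omega$ in a fixed small disc. This solution is analytic in $T$ and satisfies

$$\omega=\omega_0(\eta,v)+O(\mathcal E),\qquad\omega_0=\frac\eta{2(1-v)}+O(\eta^2),\tag{20}$$

where $\omega_0$ is the analytic solution of the equation with the sums omitted. By (17), as $\eta\to0$ and $\operatorname{Re}T\to\infty$,

$$\frac t{t_*}=1+\eta^2g_2(\eta,v)-4\mathcal E\big(\sin^2\chi+o(1)\big),\qquad g_2(0,v)=\frac1{4(1-v)^2},\tag{21}$$

with $g_2$ analytic near $(0,b)$.

### 6.4 Asymptotics at $r=r_c$

Let $\eta=0$. Since $\omega\to0$, the end of the branch is the solution (20).

By (21) and Cauchy's estimates, the derivative of $T\mapsto\log(1-t/t_*)$ tends to $-(2-2b)$, uniformly for $|\operatorname{Im}T|\le2\pi$. This map is therefore injective on a half-strip, and its image contains a half-strip $|\operatorname{Im}|\le\pi$. So $T$ is an analytic function of $t$ in a slit neighbourhood of $t_*$, and there $1-t/t_*\sim4\mathcal E\sin^2\chi$.

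By (15), (20) and (21), each of $\psi$, $L$ and $R$ is a constant plus $O(\mathcal E)$. Then (9) and (18) give

$$\Psi=\text{const}-c\,(v-b)+O(\mathcal E).$$

If $b>0$, then $v-b\sim2b\varepsilon^{2b}\sim c(1-t/t_*)^{b/(1-b)}$, and this exponent lies in $(0,1)$. So $\rho=t_*$ and

$$Z_N\sim c\rho^{-N}N^{-1-1/(1-b)}.$$

If $b=0$, then $v=1/T$ and $dT/dt\sim1/(2(t_*-t))$. Hence $\Psi'(t)\sim c(1-t/t_*)^{-1}\log^{-2}\frac1{1-t/t_*}$. So $\rho=t_*$ and

$$Z_N\sim c\rho^{-N}N^{-2}(\log N)^{-2}.$$

We turn to $X_N$. The real part of the first equation in (14) gives $x_\infty=\text{const}+O(\mathcal E)$. Also $J_0(\mathrm iT+y)=-\frac{\mathrm i}2+2\varepsilon\sin y+O(\varepsilon^2)$. Evaluating (13) at $\zeta=0$ and $\zeta=\mathrm iT$ gives

$$e_1=\text{const}+O(\mathcal E),\qquad e_2=\text{const}-4R\varepsilon\sin\psi+O(\mathcal E).$$

Since $\mathcal E=o(\varepsilon)$, we get $\Phi=\text{const}-(c+o(1))\varepsilon$. Finally,

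$$\varepsilon\sim c(1-t/\rho)^{1/(2-2b)}\quad(b>0),\qquad\varepsilon\sim c\,\frac{(1-t/\rho)^{1/2}}{\log\frac1{1-t/\rho}}\quad(b=0).$$

The transfer theorem gives the stated asymptotics of $X_N$.

### 6.5 Near $r_c$

Let $\eta\ne0$ be small. Compact parts of the branch depend continuously on $\eta$, and $T$ increases along the branch. So the branch joins the solution (20) and, by uniqueness, stays on it. It ends at a finite value of $T$, which tends to infinity as $\eta\to0$.

At the end, $K_1K_2=0$, so (19) gives $|\gamma_0|\sim\mathcal F\sin\chi$. That is,

$$|\omega|\sim\frac{1-b}{b^2}\,\varepsilon^{1-2b}\sin\chi\quad(b>0),\qquad|\omega|\sim4T^2\varepsilon\sin\chi\quad(b=0).\tag{22}$$

In particular $\mathcal E=o(|\omega|)$, so (20) gives $\eta\sim2(1-b)\omega$.

If $r>r_c$, then $\omega>0$, so by (19) it is $K_1$ that vanishes. Hence the region $r>r_c$ has type O. This completes the proof of Theorem 1. ∎

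For Theorem 2, evaluate (21) at the end of the branch:

$$\frac\rho{t_*}-1-\eta^2g_2(\eta,b)=(1+o(1))\frac{2\omega^2(v-b)}{1-b}-(1+o(1))\,4\mathcal E\sin^2\chi .$$

If $b>0$, then by (22) the first term on the right is asymptotic to $4\mathcal E\sin^2\chi\cdot\frac{1-b}b$. So the right side is asymptotic to

$$4\mathcal E\sin^2\chi\cdot\frac{1-2b}b\ \sim\ c\,|\eta|^{(2-2b)/(1-2b)}.$$

If $b=0$, then $T\sim\log(1/|\eta|)$ and $\mathcal E=O(\eta^2/T^2)$. So the right side is asymptotic to $\eta^2/(2\log(1/|\eta|))$.

This proves (a) and (b), with $f_0=-\log t_*-\log(1+\eta^2g_2(\eta,b))$. Analyticity away from $r_\pm$ is Lemma 7. Thus $f$ is differentiable everywhere. It is convex in $\log r$, being the limit of $N^{-1}\log Z_N$, so it is $C^1$. This completes the proof of Theorem 2. ∎

**Remark on the tree phase.** The weight of a map, divided by $Z_0$, is multiplicative over its 2-connected blocks. So $Z/Z_0=\mathcal B\big(t(Z/Z_0)^2\big)$, where $\mathcal B$ counts weighted blocks. In the tree phase, both $Z$ and $tZ^2$ are analytic in $\sqrt{1-t/\rho}$ with nonzero linear terms. Hence $\mathcal B$ is analytic at the critical value of its argument, and by Pringsheim's theorem it converges beyond that value. The block decomposition is therefore subcritical throughout $r_-<r<r_+$. This is the setting of the tree limit theorems of [17]; we do not pursue scaling limits here.
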